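\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Roman{mainthm}}
\theoremstyle{definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{sett}[thm]{Setting}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\et}{\textup{\'et}}
\newcommand{\pet}{\textup{pro\'et}}
\newcommand{\Fdiv}{\textup{Fdiv}}
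\newcommand{\Fr}{\textup{Fr}}
\newcommand{\SL}{\textup{SL}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\pr}{\textup{pr}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[\'Etale covers and $F$-divided sheaves on moduli of shtukas]
{A congruence theorem for \'etale covers of moduli of shtukas and the classification of their simple $F$-divided sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central division algebra over a global function field. We compute the \'etale fundamental group of every geometric fiber of the proper moduli spaces of $D$-shtukas with simple zeros and poles. Every finite \'etale cover, including those of degree divisible by $p$, comes from a level structure. This determines all the specialization maps in these families. We then classify the simple $F$-divided sheaves on the fibers with distinct legs, over any algebraically closed field. They are tensor constructions on the fibers of the universal shtuka.
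\end{abstract}

\maketitle

\section*{Introduction}

On a complex projective manifold one finitely generated group governs both the finite \'etale covers and the flat bundles. In characteristic $p$ there are two groups, $\pi_1^\et(X)$ and the Tannaka group $\pi_1^\Fdiv(X)$ of $F$-divided sheaves, and in general there is no discrete group behind them.

Degeneration gives a partial substitute. Extending work of Gieseker \cite{Gi73} and Lavanda \cite{Lav18} on curves, Lara, Yu and Zhang \cite{LYZ} lift Grothendieck's specialization map $\pi_1^\et(X_K)\to\pi_1^\et(X_0)$ to a map from $\pi_1^\Fdiv(X_K)$ to the algebraic hull of $\pi_1^\pet(X_0)$. These maps produce covers and $F$-divided sheaves on $X_K$. They do not say how many others there are, and the kernel of Grothendieck's map is not understood even for curves of genus two. The theorem of Esnault and Mehta \cite{EM10} and its relative versions \cite{SZ25,Lan25} give upper bounds for $\pi_1^\Fdiv$, but they take information on $\pi_1^\et$ as input.

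In this paper we find all the covers, all the specialization maps and all the simple $F$-divided sheaves for the proper moduli spaces of $\sD$-shtukas of Drinfeld, L.~Lafforgue \cite{Laf97} and Lau \cite{Lau04,Lau07}. These are higher rank relatives of Mumford curves: near suitable places they are uniformized by products of Drinfeld half spaces \cite{Stu86,AH21}. We do not use the uniformization.

Let $C$ be a smooth projective geometrically connected curve over $\F_q$ with function field $F$. Let $D$ be a central division algebra of degree $d\geq2$ over $F$. Let
\[
\sX\longrightarrow\Delta=(C\setminus T_0)^r,\qquad r=2n\geq2,
\]
be the moduli space of $\sD$-shtukas with $n$ simple zeros, $n$ simple poles, and a large level $N$ whose support $T_0$ contains the ramified places of $D$. It is smooth of relative dimension $r(d-1)$. \emph{We assume throughout that it is proper.} By Lau's criterion \cite{Lau07} this holds if
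\[
\sum_v\,[m\cdot\mathrm{inv}_v(D)]>n\qquad\text{for }0<m<d,
\]
where $[\,\cdot\,]$ is the representative in $[0,1)$. For example, a quaternion algebra ramified at four places and $n=1$ give a family of projective surfaces. Let $U\subset(D\otimes\A)^\times$ be the principal congruence subgroup of level $N$, and let $U^1$ be its subgroup of reduced norm one. For a geometric point $s=(x_1,\dots,x_r)$ of $\Delta$, let $S(s)$ be the set of closed points of $C$ that lie under one of the \emph{legs} $x_i$.

\begin{mainthm}[cf.~\ref{generic}, \ref{all fibers}]\label{I}
Let $s$ be any geometric point of $\Delta$ and let $X$ be a connected component of $\sX_s$. The monodromy of the level structures is an isomorphism
\[
\pi_1^\et(X)\ \xrightarrow{\ \simeq\ }\ U^1_{T_0}\times\prod_{v\notin T_0\cup S(s)}\SL_d(\sO_v).
\]
In particular, if $s$ specializes to $s'$, then Grothendieck's specialization map is a split surjection with kernel $\prod_{v\in S(s')\setminus S(s)}\SL_d(\sO_v)$.
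\end{mainthm}

Thus the components of the moduli space at infinite level are simply connected. For a complex Shimura variety the corresponding statement is the congruence subgroup property of its lattice. Here no lattice is given in advance, and the theorem is a statement about algebraic geometry in characteristic $p$. The analogue with only one moving leg fails, since it includes the Drinfeld--Stuhler curves, whose genus is in general at least two.

Now let $s\in\Delta(k)$ have pairwise distinct legs, where $k$ is algebraically closed, and put $C^\circ=C\setminus(T_0\cup S(s))$. For $c\in C^\circ(k)$, the fibers of the universal shtuka at the points $\Fr^{-i}(c)$ define an $F$-divided sheaf $\V_c$ of rank $d$ on $X$. Write $\mathbb S_\lambda$ for the irreducible representation of highest weight $\lambda$.

\begin{mainthm}[cf.~\ref{classification}, \ref{finite field}]\label{II}
The rule
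\[
(\lambda_c)_{c\in C^\circ(k)}\longmapsto\bigotimes_c\mathbb S_{\lambda_c}(\V_c)
\]
is a bijection from the finitely supported families of $q$-restricted dominant weights of $\SL_d$ to the isomorphism classes of simple $F$-divided sheaves on $X$. If $k=\bar\F_q$, then $\pi_1^\Fdiv(X)=\pi_1^\et(X)$.
\end{mainthm}

The proof of Theorem \ref{I} has two geometric ingredients.
\begin{enumerate}[label=(\Alph*)]
\item The supersingular locus of one leg stays connected in every connected cover of a special fiber (\ref{connectedness}), although the Hasse invariants that cut it out are not sections of ample bundles. The proof plays two legs against each other.
\item The specialization map at a place $v$ extends from $\pi_1^\et(X)$ to a larger group that contains lifts of $\SL_d(F_v)$ (\ref{extension}). So every cover is Hecke equivariant at almost all places.
\end{enumerate}
We then evaluate an equivariant cover at supersingular points. The arithmetic input is the congruence subgroup theorem of Prasad and Rapinchuk for semilocal rings.

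Several ideas come from earlier work. The link between covers, Hecke correspondences modulo $p$ and supersingular points is due to Ihara \cite{Ih75} for modular curves. The proof of \ref{surjective} adapts the ``at most one clump'' argument of Hallouin--Perret \cite{HP14} and Krishnamoorthy \cite[Theorem 9.6]{Kr18}. Obtaining a pencil from disjoint divisors is a standard use of the Hodge index theorem, see \cite{To00}. Commuting lifts and approximation in tori are familiar from \cite{PR16}.

I know of no earlier computation of these fundamental groups. The paper does not treat non-proper moduli spaces or other types of modification. For $k\neq\bar\F_q$ it does not describe the extensions between simple $F$-divided sheaves.

\section*{Notations and Conventions}

\begin{enumerate}
\item $\A$ is the ad\`ele ring of $F$, $G=D^\times$ and $G^1=\SL_1(D)$. A superscript $1$ means reduced norm one. A subscript $S$ means ``at the places in $S$'' and a superscript $S$ means ``away from $S$''. We fix a maximal order $\sD$ and isomorphisms $\sD_v\simeq M_d(\sO_v)$ for $v\notin T_0$. The group $\SL_d(F_v)$ is perfect and has no proper subgroup of finite index. We write $\Fr$ for the absolute $q$-Frobenius, and $\sigma=\mathrm{id}_C\times\Fr$.

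\item A shtuka over a scheme $B$, with legs $x_i\colon B\to C\setminus T_0$, is a chain
\[
\sigma^*\sE=\sE_0\dashrightarrow\sE_1\dashrightarrow\cdots\dashrightarrow\sE_r=\sE
\]
of locally free right $\sD\boxtimes\sO_B$-modules of rank one. The $i$-th arrow (a \emph{zero}, $\epsilon_i=1$) or its inverse (a \emph{pole}, $\epsilon_i=-1$) is an injection whose cokernel is locally free of rank $d$ on the graph of $x_i$. We have $\sum\epsilon_i=0$, and $\tau$ denotes the composite. A level structure is a trivialization of $(\sE,\tau)$ over $N\times B$. The space $\sX$ classifies these data modulo twisting by the powers of a fixed id\`ele $a$ of positive degree supported in $T_0$. We take $N$ so large that $\sX$ is a projective $\Delta$-scheme and a fine moduli space. See \cite[Chapter I]{Laf97} and \cite[\S1]{Lau04}.

\item For a geometric point $s$ of $\Delta$, let $R_s$ be the strict henselization at $s$. We embed it in the residue field of a geometric generic point $\bar\eta$. Over $R_s$, the level structures prime to $S=S(s)$ form a $U^S$-torsor $\sX^S_\infty\to\sX_{R_s}$ with a Hecke action of $G(\A^S)$. Over $\bar\eta$ we have the full tower $X_\infty$ with its action of $G(\A)$.

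\item A proper $R_s$-scheme has the same finite \'etale covers as its special fiber. If it is also smooth, then restriction of covers to $\bar\eta$ is fully faithful \cite[X]{SGA1}. We say that $Y'\to Y$ \emph{preserves connected covers} if each connected finite \'etale $Y$-scheme has nonempty connected pullback. Equivalently, the map is bijective on $\pi_0$ and surjective on $\pi_1^\et$.

\item\label{csp} Let $D'$ be a central division algebra over $F$, and let $V$ be a finite set of places containing the ramified ones. Let $\Gamma$ be the intersection of $D'^1$ with a compact open subgroup $K$ of $\prod_{v\in V}D_v'^1$. Then $\Gamma$ is dense in $K$ by strong approximation \cite{Pr77}, and \emph{every homomorphism from $\Gamma$ to a finite group extends continuously to $K$}. This is \cite[Theorem 4.3]{PR16}. Its hypothesis, the Margulis--Platonov conjecture for $\SL_1(D')$, is a theorem; see \cite{Rap06}.
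\end{enumerate}

\section{The special fibers}

\subsection{Hodge bundles}

Suppose that the legs of $s$ are pairwise distinct. By Morita equivalence the cokernel at $x_i$ is a sum of $d$ copies of a line bundle on $\sX_s$. Call this bundle $P_i$ for a zero and $P_i^{-1}$ for a pole. We write classes of line bundles additively, and $\equiv$ denotes numerical equivalence.

\begin{lem}\label{ample}
The class $P=P_1+\dots+P_r$ is ample on $\sX_s$.
\end{lem}

\begin{proof}
Let $\pr\colon C\times\sX_s\to\sX_s$ be the projection. If $N'\subset C$ is a finite subscheme away from the legs, then $\tau$ is an isomorphism along $N'$, so $\pr_*(\sE|_{N'})$ is trivialized by a finite \'etale cover. Choose a place $u$ away from the legs and put $\sH=\pr_*\sE(mu)$ with $m\gg0$. It follows that $\det\sH\equiv\delta$, where $\delta=\det R\pr_*\sE$. Comparing $\sE$ with $\sigma^*\sE$ gives $(1-q)\delta=dP$. So we must show that $-\det\sH$ is ample.

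For $N'$ of large degree and prime to $u$, the bundle $\sH$ is a subbundle of $\pr_*(\sE|_{N'})$. On a finite \'etale cover of $\sX_s$ it therefore defines a map to a Grassmannian. It suffices to show that this map is finite. Let $B$ be a smooth complete connected curve mapping to one of its fibers. Then $\sH|_B$ is trivial, so $\sE(mu)$ is a quotient of a trivial bundle on $C\times B$. It has degree zero on every $\{c\}\times B$, hence is pulled back from $C$. As $B$ is complete, the action of $\sD$, the map $\tau$ and the level structure are constant along $B$ as well. So $B\to\sX_s$ is constant.
\end{proof}

\subsection{Heights and partial Frobenius maps}

\begin{sett}\label{separated}
Call $s\in\Delta(\bar\F_q)$ \emph{separated} if its legs lie over $r$ distinct places $v_1,\dots,v_r$. For the rest of this section $s$ is separated and $S=S(s)$. Let $z_i$ be a uniformizer at $v_i$, and put $q_i=q^{\deg v_i}$. Over $R_s$ the legs are disjoint, so we may renumber them freely.

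On $\sX_s$, the completion of $\sE$ along $x_i$ corresponds by Morita equivalence to a locally free $\sO[[z_i]]$-module $M_i$ of rank $d$, with the $q_i$-linear map $\varphi=\tau^{\deg v_i}$. For a pole we replace this module by its dual. In both cases $\varphi M_i\subset M_i$ and $M_i/\varphi M_i=P_i$, where $\varphi^jM_i$ denotes the image of the linearization of $\varphi^j$.

The \emph{height} $h_i\in\{1,\dots,d\}$ of a geometric point is the largest $h$ with $z_iM_i\subset\varphi^hM_i$. At such a point $M_i$ is the sum of an \'etale part of rank $d-h_i$ and a simple part of rank $h_i$ and slope $1/h_i$. A point is \emph{basic} if all its heights equal $d$.
\end{sett}

We use the following deformation theory. By the Serre--Tate theorem for shtukas \cite[Theorem 5.10]{AH14}, deforming a point of $\sX_s$ in $\sX$ is equivalent, functorially, to deforming the $r$ local shtukas $M_i$ independently. These are the local shtukas of one-dimensional divisible $\sO_{v_i}$-modules \cite{HS19}, whose deformations are described in \cite[\S4]{Dr74}. There are two consequences.
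\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The reduced locus $\{h_i\geq b_i\text{ for all }i\}$ is smooth of pure codimension $\sum(b_i-1)$.
\item\label{D2} Suppose that at a basic point the integers of the unramified extension of $F_{v_i}$ of degree $d$ act on $M_i$, for each $i$. Then the point has a lift over the completion of $R_s$ to which all these actions extend, namely the Lubin--Tate lift.
\end{enumerate}

\begin{lem}\label{hasse}
On the reduced locus $\{h_i\geq h\}$ there is a section of $(q_i^h-1)P_i$ that vanishes exactly where $h_i>h$. If $b\leq h_i\leq b'$ on an irreducible closed subvariety $Z$, then $P_i^{\,b'-b+1}\cdot[Z]=0$ with rational coefficients.
\end{lem}

\begin{proof}
The section is multiplication by $z_i$ from $M_i/\varphi M_i$ to $\varphi^hM_i/\varphi^{h+1}M_i$. If $h$ is the generic height on $Z$, it shows that a multiple of $P_i\cdot[Z]$ is supported where $h_i>h$. The second claim follows by induction.
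\end{proof}

\begin{const}
The \emph{partial Frobenius} $\Phi_i\colon\sX_s\to\sX_s$ replaces $\sE$ by the sheaf that agrees with $\sE$ away from $v_i$, and with the image of $(\sigma^{\deg v_i})^*\sE$ under $\tau^{\deg v_i}$ near $v_i$. It replaces $M_i$ by $\varphi M_i$ and does not change the other $M_j$. So it preserves the heights, and
\[
\Phi_i^*P_i=q_iP_i,\qquad\Phi_i^*P_j=P_j\quad(j\neq i).
\]
The $\Phi_i$ commute. For sufficiently divisible $e$, the product of the $\Phi_i^{e/\deg v_i}$ is the $q^e$-Frobenius endomorphism of $\sX_s$. Hence each $\Phi_i$ is a universal homeomorphism.
\end{const}

\subsection{A connectedness theorem}

Raise the heights one leg at a time. This gives a chain $\sX_s=W_0\supset W_1\supset\dots\supset W_{r(d-1)}$, where
\[
W_{(i-1)(d-1)+h-1}=\{h_1=\dots=h_{i-1}=d,\ h_i\geq h\}.
\]
By \ref{D1}, $W_j$ is smooth of pure codimension $j$. The last term is the set of basic points.

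\begin{prop}\label{connectedness}
Let $j<r(d-1)$, and let $Z$ be an irreducible variety with a finite surjective map to a component of $W_j$. Then the preimage $Z^+$ of $W_{j+1}$ is nonempty. It is connected if $\dim Z\geq2$.
\end{prop}

\begin{proof}
We may assume that $Z$ is normal. Write $j=(i-1)(d-1)+h-1$ with $1\leq h<d$. By \ref{hasse}, $Z^+$ is the support of an effective Cartier divisor whose class is a positive multiple of $P_i$. The same lemma, applied to curves, shows that $P_i$ is nef. If $i=r$, then $P_r\equiv P$ on $Z$, so this divisor is ample and we are done. Let $i<r$, and suppose that $Z^+$ is empty or disconnected.

\emph{Step 1: there is an irreducible closed $Z'\subset W_j\setminus W_{j+1}$, complete and of dimension at least $\dim Z-1$.} This is clear if $Z^+$ is empty. Otherwise write the divisor as $A_1+A_2$ with disjoint nonempty supports. Put $e=\dim Z$, and choose $b_1,b_2>0$ such that $A=b_1A_1-b_2A_2$ satisfies $A\cdot P^{e-1}=0$. Since $A_1+A_2$ is nef and $A_1\cdot A_2=0$, we have $A^2\cdot P^{e-2}\geq0$. The Hodge index theorem gives $A\equiv0$. Over $\bar\F_q$ a numerically trivial line bundle is torsion. So a multiple of $A$ is the divisor of a morphism $Z\to\mathbb P^1$. Take for $Z'$ the image of a component of the fiber over $1$.

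\emph{Step 2: $h_r$ takes both values $1$ and $d$ on $Z'$.} The heights $h_1,\dots,h_i$ are constant on $Z'$, so $P_1,\dots,P_i$ are torsion there. Also $P_l^d\cdot[Z']=0$ for every $l$, and $\dim Z'\geq(r-i)(d-1)$. Expanding $P^{\dim Z'}\cdot[Z']>0$, we find that $\dim Z'=(r-i)(d-1)$ and
\[
P_{i+1}^{d-1}\cdots P_r^{d-1}\cdot[Z']>0.
\]
Thus $P_r^{d-1}\cdot[Z']\neq0$, and \ref{hasse} gives the claim.

\emph{Step 3: a power of $\Phi_i$ is the identity on $Z'$.} For all $m$ we have $(\Phi_i^m)^*P\equiv P$ on $Z'$. So the varieties $\Phi_i^m(Z')$ have bounded degree. They are defined over one finite field, hence are finite in number. As $\Phi_i$ is bijective, some $\Phi_i^m$ maps $Z'$ to itself, and it does so with degree one. It induces an automorphism of the normalization. The graphs of the powers of this automorphism again have bounded degree and are defined over one finite field, so it has finite order.

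\emph{Step 4.} By Step 3 the shtuka over $Z'$ has a self-quasi-isogeny $\gamma$ with $\gamma M_i=\varphi^mM_i$ for some $m>0$. The coefficients of its reduced characteristic polynomial $\chi$ are $\sigma$-invariant, so they lie in $F$. At a point with $h_r=d$, the endomorphism algebra of $(M_r[1/z_r],\varphi)$ is a division algebra. Hence $\chi$ is a power of an irreducible polynomial over $F_{v_r}$. At a point with $h_r=1$, the map $\gamma$ preserves the part of slope one, which has rank one. Hence $\chi$ has a root in $F_{v_r}$.

So all the roots of $\chi$ coincide, and $\gamma^{p^l}$ is a scalar for large $l$. Then $\varphi^{mp^l}M_i=z_i^bM_i$ for some $b>0$, and $M_i$ has no \'etale part. This contradicts $h_i=h<d$ on $Z'$.
\end{proof}

\begin{cor}\label{strata}
For $j<r(d-1)$ the inclusion $W_j\to\sX_s$ preserves connected covers. Every component of $\sX_s$ contains a basic point.
\end{cor}

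\begin{proof}
A connected \'etale cover of $W_j$ is smooth, hence irreducible. Apply \ref{connectedness} inductively.
\end{proof}

\subsection{Basic points}

\begin{lem}\label{basic}
Let $\xi\in\sX^S_\infty(\bar\F_q)$ be basic, and let $D_\xi$ be the algebra of quasi-endomorphisms of its shtuka. Then $D_\xi$ is central simple of degree $d$ over $F$, and it is a division algebra at each place of $S$. The level structure identifies $D_\xi\otimes\A^S$ with $D\otimes\A^S$, and the stabilizer of $\xi$ in $G^1(\A^S)$ is $D_\xi^1$.
\end{lem}

\begin{proof}
We have $\varphi^dM_i=z_iM_i$. So for sufficiently divisible $e$, the map $\tau^e$ identifies $(\sigma^e)^*\sE$ with the twist of $\sE$ by the divisor $-\sum_i\frac{\epsilon_ie}{d\deg v_i}v_i$. This divisor has degree zero. After replacing $e$ by a multiple, the twist is $c\sE$ with $c\in F^\times$. By Lang's theorem $c^{-1}\tau^e$ descends $\sE$ to $C\otimes\F_{q^e}$.

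The generic fiber of the descended bundle has dimension $ed^2$ over $F$. It carries commuting actions of $D$ and of the cyclic algebra of degree $e$ generated by $\F_{q^e}$ and $\tau$. Their common centralizer is $D_\xi$, which is therefore central simple of dimension $d^2$. At a place $u\notin S$, the algebra $D_\xi\otimes F_u$ acts on the Tate module, so it maps to $D_u$. At $v_i$ it maps to the endomorphism algebra of the local isoshtuka, a division algebra of degree $d$. These maps are isomorphisms by simplicity and dimension.

An element of $G(\A^S)$ fixes $\xi$ if and only if it has the form $\gamma a^m$, where $\gamma\in D_\xi^\times$ is a unit at each place of $S$. If its reduced norm is one, the product formula gives $m=0$, and then $\gamma\in D_\xi^1$. Conversely, elements of $D^1_\xi$ are units at $S$.
\end{proof}

\begin{lem}\label{local}
Let $D'$ be a central division algebra of degree $d$ over $F_v$, and let $L\subset D'$ be an unramified maximal subfield. The only closed normal subgroup of $D'^1$ containing $L^1$ is $D'^1$.
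\end{lem}

\begin{proof}
Filter $D'^1$ by congruences modulo the powers of the maximal ideal. We show that the normal closure of $L^1$ fills each graded piece. Let $Q=q^{\deg v}$. The piece of degree zero is generated by a root of unity $\zeta\in L^1$ of order $(Q^d-1)/(Q-1)>Q^{d-1}$. The piece of degree $j>0$ is a subgroup of the residue field of $L$. If $d\nmid j$, then $\zeta$ acts on it by the scalar $\zeta^{1-Q^{j'}}$ for some $0<j'<d$. This scalar is not $1$, so taking the commutator with $\zeta$ is bijective on the piece. If $d\mid j$, the piece consists of elements of trace zero, and all of these are represented in $L^1$.
\end{proof}

\section{The \'etale fundamental group}

\subsection{Parahoric level at a leg}

\begin{sett}
Let $s$ be separated and let $v=v_1$. We assume that $x_1$ is a zero. The case of a pole follows by dualizing the shtukas, which replaces $D$ by its opposite. Fix a complete lattice chain
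\[
\sO_v^d=\Lambda_0\supset\dots\supset\Lambda_{d-1}\supset z_1\Lambda_0,
\]
and put $I=\{0,\dots,d-1\}$. For nonempty $J\subset I$, let $K_J\subset\GL_d(F_v)$ be the common stabilizer of the $\Lambda_j$ with $j\in J$, and put $U_J=U^vK_J$.

Let $\sZ_J$ be the $R_s$-scheme of decreasing chains $(\sE^{(j)})_{j\in J}$ of shtukas with level structure, modulo $a^\Z$, such that $\sE^{(j)}/\sE^{(j')}$ is locally free of rank $d(j'-j)$ on $v\times B$ for $j<j'$. Its fiber over $\bar\eta$ is $X_\infty/U_J$. There are forgetful maps $\sZ_J\to\sZ_{J'}$ for $J'\subset J$, and in particular maps $\pr_j\colon\sZ_J\to\sZ_{\{j\}}=\sX_{R_s}$.

A chain is given by its largest member $\sE$ and a $\tau$-stable flag of $\sD$-submodules in $\sE|_{v\times B}$. Indeed, the determinant of $\tau$ has the same divisor on each of the resulting subsheaves, so they are shtukas with the same legs. Hence $\sZ_J$ is projective over $R_s$. Let $\sZ_J^b$ be the reduced locus in its special fiber where $h_1=d$.
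\end{sett}

\begin{lem}\label{parahoric}
The inclusion $\sZ_J^b\to\sZ_J$ preserves connected covers. Each $\pr_j\colon\sZ^b_J\to W_{d-1}$ is a universal homeomorphism, and $\pr_{j'}=\Phi_1^{j'-j}\circ\pr_j$ on $\sZ_J^b$ for $j<j'$.
\end{lem}

\begin{proof}
Over $s$, the flags in question are flags of $\varphi$-stable subspaces of $\bar M=M_1/z_1M_1$. Over the perfection of the locus $\{h_1=h\}$, the bundle $\bar M$ is the sum of a part on which $\varphi$ is bijective and a nilpotent part $\bar M_{\rm nil}$ with one Jordan block. At a geometric point, a stable subspace is the sum of some $\varphi^l\bar M_{\rm nil}$ and a subspace spanned by $\varphi$-fixed vectors. So $\sZ_{J,s}$ is finite over $\sX_s$, and over $\{h_1=h\}$ it is a finite \'etale cover up to universal homeomorphism. For $h=d$ the only stable subspaces are the $\varphi^l\bar M$. This proves the second sentence of the lemma.

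Let $Y\to\sZ_{J,s}$ be finite \'etale, and let $Y_h$ be the locus where $h_1\geq h$. For $h<d$, the preceding description and \ref{D1} show that the connected components of $Y_h\setminus Y_{h+1}$ are irreducible. Their closures have dimension at least two and are finite over components of $W_{h-1}$. By \ref{connectedness}, each closure meets $Y_{h+1}$ in a nonempty connected set. Two different closures meet only inside $Y_{h+1}$. Hence $\pi_0(Y_{h+1})\to\pi_0(Y_h)$ is bijective, and so $\pi_0(Y_d)=\pi_0(Y)$.
\end{proof}

\begin{lem}\label{monodromy}
The group $G^1(\A)$ stabilizes each connected component of $X_\infty$. The stabilizer of a component in $U_J$ is $U_J^1$.
\end{lem}

\begin{proof}
Let $f$ be a locally constant function on $X_\infty$. We show that it is $G^1(\A)$-invariant. After enlarging $N$ and $T_0$, we may assume that $f$ is $U$-invariant. Given $v\notin T_0$, choose a separated $s$ with $v_1=v$. By \ref{parahoric}, each $\pr_j\colon\sZ_I\to\sX_{R_s}$ is bijective on $\pi_0$. So $\pr_0^*f$ is also a pullback under $\pr_j$. Thus $f$ is invariant under every $K_{\{j\}}$, hence under $\SL_d(F_v)$.

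Now fix a separated $s$ and view $f$ as a function on $\sX_\infty^S$. By \ref{strata} at all levels, each component of $\sX^S_\infty$ contains a basic point $\xi$. The function $g\mapsto f(\xi g)$ on $G^1(\A^S)$ is left invariant under $D_\xi^1$. It is right invariant under $U^{1,S}$ and under $\SL_d(F_u)$ for $u\notin S\cup T_0$. By strong approximation for $\SL_1(D_\xi)$ it is constant. So $f$ is invariant under $G^1(\A^S)$, and the first paragraph handles the places of $S$.

The reduced norm maps $X_\infty$ to the corresponding tower of rank one shtukas. For fixed legs that tower is a profinite set, by Lang's theorem, and the reduced norm of $U_J$ acts freely on it. This proves the second claim.
\end{proof}

\subsection{Extending the specialization map}

\begin{const}
Fix a component $X$ of $\sX_{\bar\eta}$, a component $X_\infty^\circ$ of $X_\infty$ above it, and a universal pro-finite-\'etale cover $\tilde X\to X_\infty^\circ$. Let $\Pi$ be the group of pairs consisting of an element of $G^1(\A)$ and a lift of its action to $\tilde X$. By \ref{monodromy} there is an exact sequence
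\[
1\longrightarrow\pi_\infty\longrightarrow\Pi\longrightarrow G^1(\A)\longrightarrow1,\qquad\pi_\infty=\pi_1^\et(X_\infty^\circ).
\]
The preimage of $U^1$ is $\pi=\pi_1^\et(X)$, and we topologize $\Pi$ by making $\pi$ open. For $v\notin T_0$, let $\Pi_v\supset\pi$ be the preimage of $U^{1,v}\times\SL_d(F_v)$. We write $X_s$ for the component of $\sX_s$ to which $X$ specializes.
\end{const}

\begin{prop}\label{extension}
Let $s$ be separated and let $v\in S(s)$. The specialization map $\pi\to\pi_1^\et(X_s)$ extends to a continuous homomorphism $\Pi_v\to\pi_1^\et(X_s)$.
\end{prop}

\begin{proof}
Number the legs so that $v=v_1$. Take all base points to be the images of one geometric point of $\tilde X$. Let $\Pi_J\subset\Pi_v$ be the preimage of $U_J^1$. By \ref{monodromy} it is the fundamental group of a component of $X_\infty/U_J$. So we have maps $\Pi_J\to Q_J:=\pi_1^\et(\sZ_J)$, compatible with the forgetful maps. For $J=\{0\}$ this is the specialization map.

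By \ref{parahoric}, the maps $\pi_1^\et(\sZ_I^b)\to Q_I\to Q_J$ are surjective. On $\sZ_I^b$ we have $\pr_j=\Phi_1^j\circ\pr_0$, and $\Phi_1$ induces isomorphisms on fundamental groups. So the kernel of $Q_I\to Q_{\{j\}}$ does not depend on $j$. It follows that $Q_I\to Q_{\{0\}}$ factors uniquely through every $Q_J$. We obtain compatible homomorphisms $\Pi_J\to Q_{\{0\}}$.

The group $\Pi_v$ acts on the Bruhat--Tits building of $\SL_d(F_v)$, which is simply connected. A closed chamber is a strict fundamental domain, and the stabilizers of its faces are the $\Pi_J$. Hence $\Pi_v$ is the colimit of the $\Pi_J$ \cite[II.12.21]{BH99}, and the homomorphisms glue. The result is continuous because it is continuous on $\pi$.
\end{proof}

\subsection{Equivariant covers}

\begin{sett}\label{cover}
Let $f\colon\pi\to Q$ be a finite quotient. Put $A=f(\pi_\infty)$ and $\pi_f=\pi_\infty\cap\ker f$. Then $Y=\tilde X/\pi_f$ is a connected $A$-torsor over $X_\infty^\circ$. We want to show that $A=1$.

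By spreading out, there is a dense open $\Delta^\circ\subset\Delta$ such that $f$ factors through the specialization map at every point of $\Delta^\circ$. Let $U'\subset U^1$ be the image of $\ker f$. Choose a finite set $T\supset T_0$ such that $U'=U'_T\times U^{1,T}$, and such that each $v\notin T$ lies in $S(s)$ for some separated $s\in\Delta^\circ$. Put $H=U'_T\times G^1(\A^T)$.
\end{sett}

\begin{lem}\label{equivariant}
The action of $U'=\ker f/\pi_f$ on $Y$ extends to an action of $H$ that commutes with $A$ and lifts the Hecke action on $X^\circ_\infty$.
\end{lem}

\begin{proof}
For $v\notin T$, Proposition \ref{extension} extends $f$ to $f_v\colon\Pi_v\to Q$. Then $\pi_f=\pi_\infty\cap\ker f_v$ is normal in $\Pi_v$, so $\Pi_v/\pi_f$ acts on $Y$. Its normal subgroups $A$ and $\ker f_v/\pi_f$ intersect trivially, so they commute. The second one embeds in $U^{1,v}\times\SL_d(F_v)$ with finite index, so its image contains $U'\cdot\SL_d(F_v)$. This extends the action of $U'$ to an action of $U'\cdot\SL_d(F_v)$ that commutes with $A$.

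Let $v\neq w$ be places outside $T$. Taking the commutator with a fixed element of $\SL_d(F_w)$, acting on $Y$, gives a homomorphism $\SL_d(F_v)\to A$. It is trivial because $A$ is finite. So the actions at different places commute, and together they define an action of $H$.
\end{proof}

\begin{const}
Let $s\in\Delta^\circ$ be separated, with $S=S(s)$ disjoint from $T$. The torsor $Y/U^1_S$ is pulled back from the finite cover defined by $f$. So it extends to an $A$-torsor $\sY$ over a component of $\sX^S_\infty$, with connected special fiber. The action of $H^S$ extends to $\sY$, because restriction of covers to $\bar\eta$ is fully faithful.

Let $\xi$ be a basic point of this component. By \ref{basic} its stabilizer in $H^S$ is $D_\xi^1\cap U'_T$. The action of this group on the fiber $\sY_\xi$ gives a homomorphism
\[
\rho_\xi\colon D_\xi^1\cap U'_T\longrightarrow A,
\]
well defined up to conjugation. By item (\ref{csp}) of the conventions, it extends continuously to
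\[
\hat\rho_\xi\colon U'_T\times\prod_{v\in S}D^1_{\xi,v}\longrightarrow A.
\]
\end{const}

\begin{lem}\label{surjective}
For every open subgroup $U''_T\subset U'_T$ we have $\rho_\xi(D^1_\xi\cap U''_T)=A$.
\end{lem}

\begin{proof}
Put $H''=U''_T\times G^1(\A^{S\cup T})$. It suffices to show that $H''$ acts transitively on the points of $\sY$ above basic points. Let $W$ be the preimage in $\sY$ of the curve $W_{r(d-1)-1}$. By \ref{strata}, it is a limit of connected smooth projective curves with \'etale transition maps. One of them is $\bar W=W/(H''\cap U^S)$.

Suppose there is more than one orbit. Then the basic points of $\bar W$ split into two nonempty sets $\Sigma_1,\Sigma_2$ whose preimages in $W$ are $H''$-stable. The divisor $|\Sigma_2|\Sigma_1-|\Sigma_1|\Sigma_2$ has degree zero. We are over $\bar\F_q$, so a multiple of it is the divisor of a nonconstant function $t$.

Choose $u\notin S\cup T$. For $g\in\SL_d(F_u)$, the functions $g^*t$ and $t$ have the same divisor on $W$, so their ratio is a constant. As $\SL_d(F_u)$ is perfect, $t$ is invariant. The function field of $W$ is algebraic over $\bar\F_q(t)$. So each of its elements has a finite orbit under $\SL_d(F_u)$, and is therefore fixed. This is impossible, since $\SL_d(\sO_u)$ acts freely on $W$.
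\end{proof}

\subsection{The congruence theorem}

\begin{thm}\label{generic}
The scheme $X_\infty^\circ$ is simply connected. Thus $\pi=U^1$ and $\Pi=G^1(\A)$.
\end{thm}

\begin{proof}
We show that $A=1$ in Setting \ref{cover}. By \ref{surjective} it is enough to find one $\xi$ such that $\hat\rho_\xi$ is trivial on $\prod_{v\in S}D^1_{\xi,v}$. We do this by lifting $\xi$ to the generic fiber and specializing it somewhere else.

Central simple algebras over a global field are cyclic, so there is a cyclic extension $L/F$ of degree $d$ that splits $D$. Infinitely many places are inert in $L$. Choose separated points $s,s'\in\Delta^\circ$ such that $S=S(s)$ and $S'=S(s')$ consist of inert places, and such that $S,S',T$ are pairwise disjoint. Let $\xi$ be a basic point over $s$ in the component considered above. By \ref{basic}, $L$ splits $D_\xi$ at every place, so we may embed $L$ in $D_\xi$.

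By \ref{D2}, $\xi$ lifts to a point of $\sX^S_\infty$ over the completion of $R_s$ that is fixed by $L^1$. Choose a point $\xi_\Omega\in X_\infty^\circ(\Omega)$ above its generic point, where $\Omega$ is a large algebraically closed field. The group $L^1$, which spans $L$, acts on the shtuka at $\xi_\Omega$ by quasi-isogenies prime to $S$. This gives an embedding $\iota\colon L\to D\otimes\A$ such that $\iota(L^1)$ fixes $\xi_\Omega$ and has $S$-components in $U_S^1$. The torsor $\sY$ is trivial over the lift of $\xi$. So for $\gamma\in L^1$ close to $1$ at $T$,
\begin{equation}\label{fiber}
\rho_\xi(\gamma)=1\iff\iota(\gamma)\text{ acts trivially on the fiber of $Y$ over }\xi_\Omega.
\end{equation}

Choose a valuation ring of $\Omega$ that dominates $R_{s'}$. By properness, the image of $\xi_\Omega$ in $\sX_\infty^{S'}$ extends over it. Let $\xi'$ be the special point. If $\gamma\in L^1$ is close to $1$ at $T\cup S'$, then $\iota(\gamma)$ has $S'$-components in $U^1_{S'}$, and its part away from $S'$ fixes the extended point. So $\gamma$ specializes to a quasi-isogeny of $\xi'$.

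The torus $L^1$ has weak approximation, by Hilbert's Theorem 90. Hence there is such a $\gamma$ that generates $L$. Its characteristic polynomial is irreducible at each place of $S'$, so the local shtukas of $\xi'$ each have a single slope. Therefore $\xi'$ is basic, in particular defined over $\bar\F_q$, and $L=F[\gamma]$ embeds in $D_{\xi'}$ compatibly with $\iota$. The valuation ring is strictly henselian, so \eqref{fiber} also holds with $\rho_{\xi'}$ in place of $\rho_\xi$, for $\gamma$ close to $1$ at $T\cup S'$. Since $\hat\rho_{\xi'}$ is continuous, we conclude that
\[
\rho_\xi(\gamma)=1\quad\text{for all $\gamma\in L^1$ sufficiently close to $1$ at }T\cup S'.
\]

By weak approximation, any element of $\prod_{v\in S}L_v^1$ is a limit of elements of $L^1$ that tend to $1$ at $T\cup S'$. So $\hat\rho_\xi$ is trivial on $\prod_{v\in S}L^1_v$. By \ref{local} it is trivial on $\prod_{v\in S}D_{\xi,v}^1$.
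\end{proof}

\begin{thm}\label{all fibers}
For every geometric point $s$ of $\Delta$, the monodromy map $\pi_1^\et(X_s)\to U^{1,S(s)}$ is an isomorphism.
\end{thm}

\begin{proof}
The specialization map $U^1=\pi\to\pi_1^\et(X_s)$ is surjective, and its composite with the monodromy is the projection. So we must show that it kills $\SL_d(\sO_v)$ for each $v\in S(s)$. If $s$ is separated, this follows from \ref{extension}, because a homomorphism from $\SL_d(F_v)\subset\Pi_v$ to a profinite group is trivial.

In general, let $f$ be a finite quotient of $\pi_1^\et(X_s)$. The corresponding cover extends over $R_s$, hence over a connected \'etale neighborhood of $s$. This neighborhood contains a separated point with a leg over $v$. So $f$ factors through a specialization map at that point, and kills $\SL_d(\sO_v)$.
\end{proof}

\section{$F$-divided sheaves}

\subsection{The sheaves attached to the universal shtuka}

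\begin{sett}
Let $k$ be algebraically closed, let $s\in\Delta(k)$ have pairwise distinct legs, and let $X$ be a component of $\sX_s$. Stability means slope stability with respect to $P$. Since $k$ is perfect, an $F$-divided sheaf may be written as a sequence of vector bundles $E_i$ on $X$ with isomorphisms $\Fr^*E_{i+1}\simeq E_i$. It is determined by any tail of the sequence.

For $c\in C^\circ(k)$, the restriction of $\sE$ to $\{c\}\times X$ is Morita equivalent to a bundle $V_c$ of rank $d$. If $c\in C^\circ(\bar\F_q)$ lies over $u$, then $V_c$ is the bundle attached to the representation $\pi_1^\et(X)\to\SL_d(\sO_u)\to\SL_d(k)$ defined by $c$. The $V_c$ form a connected family, so all of them have numerically trivial determinant.

A \emph{label} is a finitely supported family $\ell=(\lambda_c)_{c\in C^\circ(k)}$ of $q$-restricted dominant weights of $\SL_d$. We regard these as weights of $\GL_d$ with last coordinate zero, and put
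\[
V(\ell)=\bigotimes_c\mathbb S_{\lambda_c}(V_c).
\]
The labels for which $V(\ell)$ has rank $m$ are the $k$-points of a scheme $\sL_m$ of finite type over $\F_q$, a union of configuration spaces of $C^\circ$. The Frobenius of $k$ acts bijectively on them.
\end{sett}

The group $U_{T_0}$ and the kernels of reduction modulo $u$ are pro-$p$ groups. So Theorem \ref{all fibers} and Steinberg's tensor product theorem \cite{St63} give a bijection
\begin{equation}\label{steinberg}
\sL_m(\bar\F_q)\ \simeq\ \{\text{irreducible continuous representations }\pi_1^\et(X)\to\GL_m(k)\}/\!\simeq.
\end{equation}
Under it, $V(\ell)$ is the bundle attached to the representation. In particular the bundles $V(\ell)$ with $\ell\in\sL_m(\bar\F_q)$ are stable and pairwise non-isomorphic.

\begin{lem}\label{unstable}
If the support of $\Fr(\ell)$ contains no leg, then $\Fr^*V(\ell)\simeq V(\Fr(\ell))$. Otherwise $\Fr^*V(\ell)$ is not semistable.
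\end{lem}

\begin{proof}
The bundle $\Fr^*V_c$ corresponds to the fiber of $\sigma^*\sE$ at $\Fr(c)$, so $\tau$ gives the first claim. Suppose that $\Fr(c)=x_i$. For a zero, $\Fr^*V_c$ has the subbundle $P_i$, the kernel of $\tau$. For a pole it has the quotient $P_i^{-1}$. In both cases it has a subbundle whose determinant is numerically $P_i$.

This class has positive degree. Indeed, intersection numbers are constant in the family $\sX$, and on a component of a separated fiber the relations $P_j^d=0$ give $P_i\cdot P^{\dim X-1}=\frac1rP^{\dim X}$. If $\lambda_c\neq0$, the top weight space in $\mathbb S_{\lambda_c}$ for the cocharacter attached to this subbundle defines a subbundle of positive degree in $\mathbb S_{\lambda_c}(\Fr^*V_c)$. The other tensor factors have degree zero.
\end{proof}

\begin{const}
A leg that lies in $C^\circ(k)$ is not defined over $\bar\F_q$, so it is not periodic under $\Fr$. Hence the support of $\Fr^{-i}(\ell)$ contains no leg for $i\gg0$. By \ref{unstable}, the bundles $V(\Fr^{-i}(\ell))$ for $i\gg0$ form an $F$-divided sheaf $\V(\ell)$. This is the sheaf $\bigotimes_c\mathbb S_{\lambda_c}(\V_c)$ of the introduction.
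\end{const}

\subsection{The classification}

\begin{lem}\label{escape}
Let $\sL$ be a scheme of finite type over $\F_q$, and let $Z\subset\sL(k)$ be a constructible set with no point in $\sL(\bar\F_q)$. Then there is an integer $b$ such that no $y$ has all of $y,\Fr(y),\dots,\Fr^b(y)$ in $Z$.
\end{lem}

\begin{proof}
The sets $Z_b=\bigcap_{0\leq j\leq b}\Fr^{-j}(Z)$ are constructible, and their closures decrease to a closed set $Z_\infty$, reached for large $b$. We have $\Fr(Z_\infty)\subset Z_\infty$. As $\Fr$ is a homeomorphism of the noetherian space $\sL(k)$, equality holds. So $Z_\infty$ is defined over $\F_q$. If it were nonempty, its dense constructible subset $Z_b$ would contain an $\bar\F_q$-point.
\end{proof}

\begin{thm}\label{classification}
The map $\ell\mapsto\V(\ell)$ is a bijection from the labels to the isomorphism classes of simple $F$-divided sheaves on $X$.
\end{thm}

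\begin{proof}
Fix the rank $m$. By \eqref{steinberg}, Lemma \ref{escape} applies to the two constructible sets
\[
Z=\{\ell:V(\ell)\text{ is not stable}\},\qquad Z'=\{(\ell,\ell'):\ell\neq\ell',\ V(\ell)\simeq V(\ell')\}.
\]
Applied to $Z$, it shows that infinitely many terms of $\V(\ell)$ are stable. The terms of a subobject have degree zero, so $\V(\ell)$ is simple. Applied to $Z'$, it shows that different labels give non-isomorphic sheaves.

Let $E=(E_i)$ be simple of rank $m$. By \cite[Proposition 2.3]{EM10} the $E_i$ are stable for large $i$, and after shifting the indices we may assume that they all are. We claim that infinitely many $E_i$ have the form $V(\ell)$.

Interpolate $E$ to a sequence for the $p$-Frobenius. In the moduli space $M$ of stable bundles (the Picard scheme if $m=1$), let $N_E$ be the intersection of the closures of the tails of this sequence. Spread out $s$, $X$, $M$ and $N_E$ over a smooth affine variety $B$ over a finite field. The density theorem of Esnault and Mehta \cite[Lemma 3.8, Theorem 3.14]{EM10} states that the closed points of $N_{E,B}$ corresponding to Frobenius periodic bundles are dense in $N_{E,B}$.

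Such a bundle lives on a closed fiber of $X_B$. By \cite{LS77} it comes from an irreducible representation of the fundamental group of that fiber, and so does each of its Frobenius pullbacks. By \eqref{steinberg} for that fiber, they all have the form $V(\ell)$. Write $q=p^e$, and consider the set of points of $M_B$ whose pullbacks under the powers $0,\dots,e-1$ of the $p$-Frobenius all have the form $V(\ell)$. This set is constructible, and it contains a dense subset of $N_{E,B}$. So it contains a dense open subset of $N_E$, and therefore infinitely many terms of the interpolated sequence. The claim follows.

If $E_i\simeq V(\ell_i)$, then \ref{unstable} and the stability of $E_{i-1},\dots,E_0$ give $E_{i-j}\simeq V(\Fr^j(\ell_i))$ for $0\leq j\leq i$. So every $E_i$ has a label $\ell_i$. By \ref{escape} for $Z'$, this label is unique for large $i$. Hence $\ell_i=\Fr^{-i}(\ell)$ for one label $\ell$ and all large $i$. An $F$-divided sheaf on a smooth projective variety is determined by the isomorphism classes of its terms \cite[Proposition 1.7]{Gi75}, so $E\simeq\V(\ell)$.
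\end{proof}

\begin{cor}\label{finite field}
If $k=\bar\F_q$, then every $F$-divided sheaf on $X$ is trivialized by a finite \'etale cover. Thus $\pi_1^\Fdiv(X)=\pi_1^\et(X)=U^{1,S(s)}$.
\end{cor}

\begin{proof}
For simple objects this follows from \ref{classification} and \eqref{steinberg}. An arbitrary object therefore becomes unipotent on a finite \'etale cover. On a smooth projective variety a unipotent $F$-divided sheaf has finite \'etale monodromy \cite{dS07}.
\end{proof}

\begin{thebibliography}{SGA1}

\bibitem[AH14]{AH14} E.~Arasteh Rad, U.~Hartl, \emph{Local $\mathbb P$-shtukas and their relation to global $\mathfrak G$-shtukas}, M\"unster J. Math. 7 (2014).

\bibitem[AH21]{AH21} E.~Arasteh Rad, U.~Hartl, \emph{Uniformizing the moduli stacks of global $\mathfrak G$-shtukas}, Int. Math. Res. Not. (2021).

\bibitem[BH99]{BH99} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

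\bibitem[Dr74]{Dr74} V.~Drinfeld, \emph{Elliptic modules}, Mat. Sb. 94 (1974).

\bibitem[dS07]{dS07} J.~P.~dos Santos, \emph{Fundamental group schemes for stratified sheaves}, J. Algebra 317 (2007).

\bibitem[EM10]{EM10} H.~Esnault, V.~Mehta, \emph{Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. 181 (2010).

\bibitem[Gi73]{Gi73} D.~Gieseker, \emph{Stable vector bundles and the Frobenius morphism}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem[Gi75]{Gi75} D.~Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa 2 (1975).

\bibitem[HP14]{HP14} E.~Hallouin, M.~Perret, \emph{Recursive towers of curves over finite fields using graph theory}, Mosc. Math. J. 14 (2014).

\bibitem[HS19]{HS19} U.~Hartl, R.~K.~Singh, \emph{Local shtukas and divisible local Anderson modules}, Canad. J. Math. 71 (2019).

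\bibitem[Ih75]{Ih75} Y.~Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.

\bibitem[Kr18]{Kr18} R.~Krishnamoorthy, \emph{Correspondences without a core}, Algebra Number Theory 12 (2018).

\bibitem[Laf97]{Laf97} L.~Lafforgue, \emph{Chtoucas de Drinfeld et conjecture de Ramanujan--Petersson}, Ast\'erisque 243 (1997).

\bibitem[Lan25]{Lan25} A.~Langer, \emph{Relative Gieseker's problem on $F$-divided bundles}, arXiv:2510.10583.

\bibitem[Lau04]{Lau04} E.~Lau, \emph{On generalised $\mathcal D$-shtukas}, Bonner Math. Schriften 369 (2004).

\bibitem[Lau07]{Lau07} E.~Lau, \emph{On degenerations of $\mathcal D$-shtukas}, Duke Math. J. 140 (2007).

\bibitem[Lav18]{Lav18} E.~Lavanda, \emph{Specialization map between stratified bundles and the pro-\'etale fundamental group}, Adv. Math. 335 (2018).

\bibitem[LS77]{LS77} H.~Lange, U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977).

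\bibitem[LYZ]{LYZ} M.~Lara, J.-K.~Yu, L.~Zhang, \emph{A theorem on meromorphic descent and the specialization of the pro-\'etale fundamental group}, arXiv preprint, March 2021.

\bibitem[Pr77]{Pr77} G.~Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. 105 (1977).

\bibitem[PR16]{PR16} G.~Prasad, A.~Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016); arXiv:1503.03713.

\bibitem[Rap06]{Rap06} A.~Rapinchuk, \emph{The Margulis--Platonov conjecture for $\mathrm{SL}_{1,D}$ and $2$-generation of finite simple groups}, Math. Z. 252 (2006).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[St63]{St63} R.~Steinberg, \emph{Representations of algebraic groups}, Nagoya Math. J. 22 (1963).

\bibitem[Stu86]{Stu86} U.~Stuhler, \emph{$p$-adic homogeneous spaces and moduli problems}, Math. Z. 192 (1986).

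\bibitem[SZ25]{SZ25} X.~Sun, L.~Zhang, \emph{The \'etale fundamental group and $F$-divided sheaves in characteristic $p>0$}, arXiv:2509.24360.

\bibitem[To00]{To00} B.~Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).

\end{thebibliography}
\end{document}
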